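\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,lmodern,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}

\title{Einstein manifolds of finite volume with non-symmetric cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Complete Einstein manifolds of finite volume occur as limits of compact
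ones, and they are the starting point of the Dehn filling construction
\cite{And06,Bam12}. The basic examples are locally symmetric, with ends
which are quotients of horoballs.

Symmetric spaces form only a small part of the homogeneous Einstein
manifolds of negative scalar curvature: Einstein solvmanifolds come in
continuous families \cite{Heb98}. Such a space can be written
$S=\R\ltimes G$, where $G$ is unimodular and the volume element of the
orbits $\{r\}\times G$ decays exponentially in $r$. If a discrete group of
isometries preserves $r$ and acts freely and cocompactly on its levels, we
call the quotient of $\{r\geq0\}$ a \emph{cusp} of $S$. This leads to the
following question. Can an end of a complete Einstein manifold of finite
volume be modelled on a cusp of a \emph{non-symmetric} Einstein
solvmanifold?

Without the Einstein equation there is much flexibility: Ontaneda
\cite{Ont20} realised almost flat manifolds as cusp sections in pinched
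negative curvature. On the Einstein side, the closest result is due to
Thompson \cite{Tho23}, who constructed complete Einstein metrics of
cohomogeneity one with an end asymptotic to a cusp of $S$. His metrics have
a second end, of infinite volume. The same is true of the
quaternionic-K\"ahler examples of \cite{CRT21} and of the four-dimensional
examples of \cite{LL26}. To our knowledge, no example of finite volume was
known. In this article we answer the question affirmatively in every
dimension $n\geq5$.

Put $d=n-2$, and let $A\in GL_d(\Z)$ have infinite order. We suppose that
$A$ has a unipotent power (the \emph{Nil case}), or is diagonalisable over
$\mathbb C$ (the \emph{Sol case}). Its Jordan decomposition is then
$A=Ke^B$, where $K$ is elliptic and commutes with $B$, and $B\neq0$ is trace
free and respectively nilpotent or diagonalisable over $\R$. The group
$G=\R^d\rtimes_B\R$ has an Einstein extension $S_A=\R\ltimes G$, recalled
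in section \ref{sec:models}. Let $Y$ be the mapping torus of $A$ acting on
$\R^d/\Z^d$.

\begin{theo}\label{th:main}
  Let $n\geq4$ and let $A$ be as above. There is a complete connected
  $n$-manifold with $\Ric=-(n-1)g$, finite volume, bounded curvature and
  finitely many ends, which has an end $[0,\infty)\times Y$ asymptotic to a
  cusp of $S_A$. Each of the other ends is of the same kind, or is
  asymptotic to a real hyperbolic cusp.
\end{theo}

Here asymptotic means that the difference of the metrics decays
exponentially in $r$, together with two derivatives. For $n=4$ or $5$, every
$A$ of infinite order satisfies the hypothesis.

In the Sol case, $S_A$ is the group $\R^2\ltimes\R^d$ with weights
$(1,b_i)$, where the $b_i$ are the eigenvalues of $B$. Such an Einstein
solvmanifold exists for every nonzero $(b_i)$ with $\sum b_i=0$, taken up to
scale and order. This is a family with $n-4$ parameters.

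\begin{coro}
  For each $n\geq5$, infinitely many non-symmetric Einstein solvmanifolds
  model a cusp of a complete Einstein $n$-manifold of finite volume. They
  include a dense subset of the above family. There are also non-symmetric
  examples whose cusp group is nilpotent of any given step between $2$ and
  $n-2$.
\end{coro}

Indeed, isometric completely solvable groups are isomorphic \cite{Ale71}.
Comparing with the Iwasawa groups, we see that $S_A$ is symmetric only if
$G$ is the three-dimensional Heisenberg group, or if $B$ has exactly two
distinct eigenvalues. For the density, let the totally positive units of a
totally real field of degree $d$ act on its ring of integers: by Dirichlet's
theorem their logarithms form a lattice in $\{\sum b_i=0\}$. For the last
assertion take $A$ unipotent.

The proof has three steps. First we study the linearised Einstein equation
on Thompson's metrics. The required nondegeneracy comes from a concavity
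property of the Einstein--Hilbert action.

The second step is arithmetic, and contains the main new construction. We
replace the end of infinite volume by a piece whose curvature is
$-1+O(1/N)$, and whose volume is only polynomial in $N$. It is assembled
from arithmetic hyperbolic manifolds defined by a slowly varying quadratic
form. Cutting such manifolds along hypersurfaces goes back to
\cite{GT87,GPS88,CD95}. Here we exchange two different manifolds along two
\emph{intersecting} hypersurfaces, and this allows the shape of a cusp to
drift.

Finally we perturb to an Einstein metric. As in \cite{FP20}, the size of the
manifold has to be balanced against the error; see \cite{Jac25} for other
perturbation theorems on closed almost hyperbolic manifolds. We use an $L^p$
estimate with $p$ large, so that the volume costs only a small power of $N$.

\section{The models}\label{sec:models}

Put $m=n-1$; all Einstein metrics satisfy $\Ric=-mg$. Let $P=\Delta_L+2m$,
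where $\Delta_L$ is the Lichnerowicz Laplacian, and let
$\cB=\delta+\frac12d\Tr$. The linearisation of $\Ric+mg$ is
$\frac12P-\delta^*\cB$, and at an Einstein metric
\begin{equation}\label{eq:bianchi}
  2\cB\delta^*=\nabla^*\nabla+m,\qquad \cB P=(\nabla^*\nabla+m)\cB .
\end{equation}

Write $Y$ as the quotient of $\R^d\times\R$ by $\Z^d$ and
$(x,t)\mapsto(A^{-1}x,t+1)$. Choose a $K$-invariant Euclidean norm on $\R^d$
for which $B$ is symmetric (Sol case), or $[[B,B^T],B]$ is a multiple of $B$
(Nil case; use the Jacobson--Morozov theorem in the centraliser of $K$). The
metric
$$ \gamma=dt^2+\gamma_t,\qquad \gamma_t=|e^{tB}dx|^2, $$
is left invariant on $G$ and descends to $Y$. It is a Ricci soliton, see
\cite{Lau11}: its Ricci endomorphism is a negative multiple of an
endomorphism $\beta$ of trace $1$, and $|\beta|^2-\beta$ is a derivation. In
the Nil case this derivation is positive definite. In the Sol case it is the
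projection on $\R^d$.

By the \emph{small orbits} we mean $Y$ itself in the Nil case, and the torus
fibres in the Sol case. A tensor on $\R\times Y$ is \emph{invariant} if its
components in a left invariant frame are constant along the small orbits.
Let $\fd$ be the space of symmetric derivations of the Lie algebra of $G$
which commute with $\beta$ and $K$, and are trace free and divergence free.

\begin{prop}\label{prop:model}
  On $X=\R\times Y$ there is a complete Einstein metric $g_X=dr^2+g_r$,
  with $g_r$ left invariant, which has the following properties.
  \begin{enumerate}
  \item For $r\to-\infty$, one has
    $g_r=\mathrm{const}\cdot e^{-2r}\gamma\,(1+O(e^{2r}))$. For
    $r\to+\infty$, the metric converges exponentially to a cusp of $S_A$,
    and the small orbits shrink exponentially.
  \item If $u\in\fd$, then $g_Xe^u$ is Einstein, $\cB u=0$ and $Pu=0$.
  \item On invariant tensors, $P$ converges exponentially for
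    $r\to+\infty$ to
    $$P_\infty=-\partial_r^2+H\partial_r+L,$$
    where $H>0$ is the decay rate of the volume element, $L\geq0$ and
    $\ker L=\fd$.
  \item There is no nonzero invariant solution of $Ph=0$ in $L^2(X)$.
  \end{enumerate}
  Assertions (2) and (3) also hold on a hyperbolic cusp
  $dr^2+e^{-2r}g_{T^m}$, the small orbits being the tori and $\fd$ the
  space of constant trace free symmetric tensors on $T^m$.
\end{prop}

The metric is the one found in \cite{Tho23}. We recall its construction
because we need its equations.

\begin{proof}
  Put $\beta_0=\beta-\frac1m$ and $\nu=|\beta_0|^2>0$. We look for
  $D=-\frac12g_r^{-1}g_r'$ in the form $D=\xi-\zeta\beta_0$, that is
  $$ D=(\xi-\nu\zeta)+\zeta(|\beta|^2-\beta). $$
  Then $g_r$ moves by homotheties and automorphisms, so
  $\Ric(g_r)=-\kappa\beta$ with $\kappa'=2(\xi-\nu\zeta)\kappa$. The mixed
  Einstein equations hold since $\beta$ is divergence free. The others are
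  $$ \xi'=\xi^2+\tfrac\nu m\zeta^2-1,\qquad \zeta'=m\xi\zeta-\kappa,\qquad
     \kappa=m(m-1)(1-\xi^2)+\nu\zeta^2, $$
  and they imply the equation for $\kappa'$.

  This planar system has one fixed point with $\xi,\kappa>0$. There
  $\xi=\nu\zeta$, so $D$ is a derivation, and this defines $S_A$. At this
  point the Jacobian determinant is $-2m\xi^2-2\xi\zeta<0$. The off-diagonal
  entries of the Jacobian are positive whenever $\xi,\zeta>0$. Hence one
  branch of the stable manifold has $\xi'<0<\zeta'$, and these signs persist
  when $r$ decreases; they force $\xi<1$ and $m\xi\zeta>\kappa>0$. So the
  branch comes from the fixed point $(1,0)$, where the eigenvalues are $2$
  and $m$. This proves (1). Note that $D>0$ along the solution.

  For $u\in\fd$, the metric $g_Xe^u$ is locally the pull-back of $g_X$ by an
  automorphism. In particular $\Tr(u\beta)=0$, since the scalar curvature of
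  $g_r$ is unchanged. Therefore $\Tr(uD)=0$ and $\cB u=0$, which gives (2).

  For (3) and (4) we change gauge. Let $h$ be an invariant solution of the
  linearised Einstein equation, and $V=f\partial_r+W$ an invariant vector
  field with $W$ tangent to $Y$. In an orthonormal frame parallel in $r$,
  the mixed part of $2\delta^*V$ is $W'+DW+d_Yf$. The tangential part of
  $\delta^*V$ is $-fD+\delta_Y^*W$, and $\delta_Y^*W$ has no trace along the
  small orbits. So we can choose $f$ algebraically, and then $W$ by
  integration, so that $\tilde h=h-\delta^*V$ has no mixed part and no trace
  along the small orbits.

  For a metric $e^{2\phi}dr^2+g_r$, the action $\int(\Scal+m(m-1))$ is, up
  to boundary terms,
  $$ \int v\,(e^{-\phi}T+e^\phi U),\qquad T=(\Tr D)^2-\Tr D^2,\quad
     U=\Scal(g_r)+m(m-1), $$
  where $v$ is the volume element of $g_r$. At our solution $T=U>0$.
  Consider a variation with parameter $\varepsilon$, tangent to $\tilde h$,
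  with $\phi=\varepsilon\varphi$. The linearised constraint is
  $2vU\varphi=\partial_\varepsilon(vT-vU)$. After using it to eliminate
  $\varphi$, the second variation is $-2J$, where
  $$ J=\int\big(vU\varphi^2-\tfrac12\partial_\varepsilon^2(vT+vU)\big). $$

  In the Nil case take $g_re^{2\varepsilon\psi}$, with $\psi(r)$ symmetric
  and trace free. Then $v$ and $\Tr D$ are fixed. Up to second order,
  $\Tr D^2$ becomes
  $|D-\varepsilon\psi'|^2+\varepsilon^2|[D,\psi]|^2$. The scalar curvature
  becomes $-\frac14|e^{\varepsilon\psi}\cdot\mu|^2$, where $\mu$ is the Lie
  bracket. So
  \begin{equation}\label{eq:Jnil}
  \begin{gathered}
    J=\int v\,\big(|\psi'|^2+|[D,\psi]|^2+\tfrac12|\psi\cdot\mu|^2
       +U\varphi^2\big),\\
    U\varphi=-\zeta\la\beta,\psi'\ra-\kappa\la\beta,\psi\ra .
  \end{gathered}
  \end{equation}

  In the Sol case write $g_r=a^2dt^2+k(dx+\theta\,dt,dx+\theta\,dt)$, with
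  $\det k$ a fixed function of $r$. With $D_k=-\frac12k^{-1}k'$ and
  $C_k=\frac12k^{-1}\partial_tk$, one has
  \begin{align*}
    vT&=\sqrt{\det k}\,\Big(-2a'\Tr D_k+a\big((\Tr D_k)^2-\Tr D_k^2\big)
         -\frac{|\theta'|_k^2}{2a}\Big),\\
    vU&=\sqrt{\det k}\,\Big(m(m-1)a-\frac{\Tr C_k^2}a\Big).
  \end{align*}
  At our solution $D_k$ is scalar, $C_k=B$ and $\theta=0$. The variation
  $(a(1+\varepsilon c),ke^{2\varepsilon\psi},\varepsilon\theta)$ gives
  \begin{equation}\label{eq:Jsol}
    J=\int v\,\Big(|\psi'|^2+\frac{|\theta'|_k^2}{2a^2}
      +\frac{|\partial_t\psi-cB|^2+|[B,\psi]|^2}{a^2}+U\varphi^2\Big).
  \end{equation}

  Now let $h$ be as in (4). In the Sol case we may suppose that it is a
  single Fourier mode in $t$. All its derivatives are in $L^2$, so $\cB h=0$
  by \eqref{eq:bianchi}, and $h$ solves the linearised Einstein equation.
  Integrate the equation for $W$ from $-\infty$. Since $D\geq0$ and
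  $-v'/v=\Tr D$ has a positive lower bound, Hardy's inequality shows that
  $V$ and its derivatives are in $L^2$. Thus $\tilde h$ is a solution in
  $W^{1,2}$, and $J=0$. By \eqref{eq:Jnil} or \eqref{eq:Jsol}, $\psi$ and
  $\theta$ do not depend on $r$, so they vanish by integrability at
  $-\infty$. Then $c=\varphi=0$. Hence $h=\delta^*V$, and $V=0$ by
  \eqref{eq:bianchi}. This proves (4).

  The form of $P_\infty$ is clear, and it remains to study $L$. In the Nil
  case $L$ is a symmetric matrix. Suppose $Lh_0=lh_0$ with $l\leq0$. Choose
  a root of $\lambda^2-H\lambda=l$ with
  $0\leq\operatorname{Re}\lambda\leq H/2$, so that $h=e^{\lambda r}h_0$
  solves $Ph=0$ on $S_A$. On invariant 1-forms $e^{\lambda r}\omega$, the
  operator $\nabla^*\nabla+m$ acts as $m-l$ plus a nonnegative matrix, so it
  is injective. Hence $\cB h=0$, and we change gauge with
  $V=e^{\lambda r}V_0$.

  On $S_A$ the coefficients in \eqref{eq:Jnil} are constant and
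  $v=e^{-Hr}$. Integrating the cross term by parts gives
  $J=\int v\,(\la M_1\psi',\psi'\ra+\la M_0\psi,\psi\ra)$, with $M_1>0$ and
  $$ \la M_0\psi,\psi\ra=|[D,\psi]|^2+\tfrac12|\psi\cdot\mu|^2
     +U^{-1}(\kappa^2+H\zeta\kappa)\la\beta,\psi\ra^2 . $$
  The Euler--Lagrange equation for $\psi=e^{\lambda r}\psi_0$ is
  $M_0\psi_0=lM_1\psi_0$. So either $\psi_0=0$, or $l=0$ and $\psi_0$ is a
  derivation commuting with $\beta$. A symmetric derivation of a nilpotent
  Lie algebra is divergence free, because $\Tr(\psi_0\ad_Z)=0$ for each of
  its eigenvectors $Z$. In both cases $\tilde h\in\fd$. Then
  $\cB\delta^*V=0$, so $V=0$, and (3) follows. The hyperbolic cusp is the
  case $\mu=0$, $\zeta=\kappa=0$.

  In the Sol case, $S_A$ has the metric
  $g_{\R^2}+\sum e^{2\alpha_i}dx_i^2$, where the linear forms $\alpha_i$ on
  $\R^2$ satisfy $\sum\alpha_i\otimes\alpha_i=mg_{\R^2}$. With $t$ rescaled
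  to arc length, $L=L_0-\partial_t^2$. Here $L_0$ is the matrix of the form
  $\sum|\nabla_{E_i}h|^2-2\la\mathring Rh,h\ra$, with
  $E_i=e^{-\alpha_i}\partial_{x_i}$. Split $h$ into its part $h_0$ on
  $\R^2$, its mixed parts $h_i\in\R^2$ and its components $h_{ij}$ along the
  fibre. One finds
  \begin{multline*}
    \la L_0h,h\ra=2m|h_0|^2+2\sum_i(m+|\alpha_i|^2)|h_i|^2\\
    +\sum_{i\neq j}|\alpha_i-\alpha_j|^2h_{ij}^2
    +2\Big|\sum_ih_{ii}\alpha_i\Big|^2 .
  \end{multline*}
  So $L\geq0$. Its kernel consists of the constant endomorphisms of the
  fibre which commute with $B$ and $K$ and satisfy $\Tr h=\Tr(hB)=0$. This
  is $\fd$.
\end{proof}

\begin{rema}\label{rem:small}
  Fix once and for all the origin of $r$ on the solution of the planar
  system. Rescaling the norm on $\R^d$ does not change the universal cover
  of $X$, but rescales the torus fibres. In the Nil case, the norm
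  $|e^{s[B,B^T]}\cdot|$ also gives the same universal cover. It multiplies
  $|B|$, and hence the length of the base circle at $r=0$, by an arbitrary
  factor. So the diameter $\delta_0$ of the small orbits at $r=0$ can be
  made as small as we like. The operator $P$ on invariant tensors is not
  affected.
\end{rema}

\section{Arithmetic construction of approximate solutions}\label{sec:arith}

Fix a norm on $\R^d$ as above. Let $X_N$ be the model associated with
$\gamma^N=dt^2+N^{-2}\gamma_t$. In this section the constants $C$, and those
in $O(\cdot)$, do not depend on $N$. The exponents $c$ depend only on $n$.
We shall prove:

\begin{prop}\label{prop:approx}
  For arbitrarily large $N$, there is a complete connected Riemannian
  $n$-manifold $(M,g)$ with finitely many ends, such that:
  \begin{enumerate}
  \item each end is isometric either to the part $\{r\geq C-\log N\}$ of
    $X_N$, or to the part $\{r\geq-1\}$ of a hyperbolic cusp whose torus
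    $\{r=0\}$ has diameter at most $1$; the first type occurs;
  \item outside these ends, the curvature tensor differs from that of
    constant curvature $-1$ by $O(1/N)$, and each of its covariant
    derivatives is $O(1/N)$;
  \item the volume of $M$ is at most $N^c$, and each unit ball centred
    outside the sets $\{r>0\}$ has volume at least $N^{-c}$.
  \end{enumerate}
\end{prop}

We begin by discretising the path $\gamma_t$, which satisfies
$\gamma_{t+1}=A^*\gamma_t$. The squares of the $d(d+1)/2$ linear forms $x_i$
and $x_i+x_k$ $(i<k)$ form a basis of the lattice of integral symmetric
matrices. Let $N$ be a multiple of $d(d+1)$. For $0\leq j<N$, let $\ell_j$
run cyclically through these linear forms when $j$ is even, and put
$\ell_j=x_1$ when $j$ is odd. For a fixed small $\epsilon>0$, there are
quadratic forms $f_0,\dots,f_N$, with matrix entries in $3\Z$, such that
$$ f_j=\epsilon N\gamma_{j/N}+O(1),\qquad f_N=A^*f_0,\qquad
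   f_{j+1}=f_j+c_j\ell_j^2, $$
where $c_j\in\{0,\pm3\}$, and $c_j=0$ for odd $j$. To see this, add to
$\epsilon N\gamma_t$ a bounded affine function of $t$, so that its endpoints
become $f_0$ and $A^*f_0$. Its coefficients then move by at most $1$ during
each cycle, and we round them to $3\Z$ at the end of each cycle. Extend the
data to all $j\in\Z$ by $f_{j+N}=A^*f_j$ and $\ell_{j+N}=A^*\ell_j$.

Let $(x,\tau)$ be the coordinates on $\Z^m=\Z^d\times\Z$, and choose
$b=\epsilon N+O(1)$ in $3\Z$. Put
$$ F_{2j}=f_j+b\tau^2,\qquad
   F_{2j+1}=F_{2j}+c_j\ell_j(\ell_j+\tau)=F_{2j+2}+c_j\ell_j\tau . $$
Then, for all $s\in\Z$,
\begin{equation}\label{eq:F}
  F_s=\epsilon N(\gamma_{s/2N}+\tau^2)\,(1+O(1/N)).
\end{equation}
The forms $F_{2j}$ and $F_{2j+1}$ agree on the two hyperplanes $\ell_j=0$
and $\ell_j+\tau=0$. The forms $F_{2j+1}$ and $F_{2j+2}$ agree on $\tau=0$.

We now attach to these forms hyperbolic manifolds which agree along the
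corresponding hypersurfaces. For this we work inside a single even
unimodular lattice,
$$ \Lambda=\Z^m\oplus(\Z^m)^*\oplus\Z^2,\qquad
   Q(x,\alpha,k,l)=\alpha(x)-kl, $$
with bilinear form defined by $\la z,z\ra=2Q(z)$. Let
$\Gamma\subset O(\Lambda)$ be the principal congruence subgroup of level
$3$, which is torsion free.

A \emph{frame of index $s$} is a linear map $a:\Z^m\to\Lambda$, congruent
modulo $3$ to the inclusion, such that $Q\circ a=-F_s$. The real orthogonal
complement $a^\perp$ has signature $(n,1)$. So
$$ W_s=\Gamma\backslash\{(a,z):\ a\text{ a frame of index }s,\
   z\in a^\perp,\ \la z,z\ra=-1\} $$
is a complete hyperbolic $n$-manifold, perhaps disconnected.

A \emph{wall vector} for $a$ is an isotropic vector $e\in\Lambda$ such that
$e\equiv(0,\alpha,0,0)$ modulo $3$, where $\alpha=\la e,a(\cdot)\ra$. We
call $\alpha$ its \emph{label}. Let $(\cdot,\cdot)$ be the scalar product
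dual to $2F_s$. The projections of wall vectors on $a^\perp$ satisfy
\begin{equation}\label{eq:proj}
  \la e^\parallel,e'^\parallel\ra=\la e,e'\ra+(\alpha,\alpha').
\end{equation}
In particular, if $\alpha\neq0$, the equation $\la z,e\ra=0$ defines a
cooriented hyperplane, called an \emph{$\alpha$-wall}. For $|2j-s|$ bounded,
the labels $\tau$, $\ell_j$ and $\ell_j+\tau$ have
$(\alpha,\alpha)=O(1/N)$.

\begin{lemm}\label{lem:walls}
  Let $e,e'$ be wall vectors whose labels are nonzero, of square norm at
  most $1/10$. If the walls are at distance at most $2$, then
  $\la e,e'\ra=0$, and $e\pm e'$ are wall vectors. If moreover the labels
  are equal, then $e-e'$ is an isotropic vector of $a^\perp$. In particular,
  two such wall vectors with the same label are equal or have disjoint
  walls.
\end{lemm}

\begin{proof}
  By \eqref{eq:proj}, the integer $|\la e,e'\ra|$ is at most
  $(1+\cosh2)/10<1$. For the last assertion, note that a nonzero isotropic
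  vector of $a^\perp$ is not orthogonal to a timelike one.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:approx}]
  \emph{Gluing.} Suppose that $F_s-F_{s'}=\lambda\alpha$, with
  $\lambda\in3(\Z^m)^*$. If $e$ is a wall vector of label $\alpha$ for a
  frame $a$ of index $s$, then
  \begin{equation}\label{eq:cross}
    a'=a+\lambda\otimes e
  \end{equation}
  is a frame of index $s'$. Vectors orthogonal to $e$ have the same products
  with $a$ and with $a'$. So $(a,z)\mapsto(a',z)$ is an isometry from the
  $\alpha$-walls of $W_s$ onto those of $W_{s'}$. Moreover, $a$ and $a'$
  have the same wall vectors orthogonal to $e$, with the same labels.

  Apply this to $W_{2j}$ and $W_{2j+1}$, for the two labels $\ell_j$ and
  $\ell_j+\tau$. Suppose that walls $e,e'$ with these labels meet at $z$.
  Then $\la e,e'\ra=0$, so both isometries preserve the locus where the two
  families cross. They also agree there. Indeed the two frames given by
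  \eqref{eq:cross} differ by the transvection
  $$ 1+c_j\big(\la\cdot,e\ra e'-\la\cdot,e'\ra e\big)\in\Gamma, $$
  which fixes $z$, $e$ and $e'$.

  Cut both manifolds along both families. Glue the positive side of each
  wall to the negative side of the corresponding wall of the other manifold.
  The result $V_j$ is a hyperbolic cone manifold. Its singular set is a
  submanifold of codimension 2, surrounded by four sectors which come
  alternately from $W_{2j}$ and $W_{2j+1}$. By \eqref{eq:F} and
  \eqref{eq:proj}, corresponding sectors of the two manifolds have angles
  which differ by $O(1/N)$. If $c_j=0$, then $V_j$ is nonsingular.

  By lemma \ref{lem:walls}, wherever two walls with labels among $\tau$,
  $\ell_j$, $\ell_j+\tau$ cross, there is a wall with the third label
  through their intersection. The $\tau$-wall passes through the two
  opposite sectors where $\la z,e\ra$ and $\la z,e'\ra$ have the same sign,
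  and these remain opposite in $V_j$. So the $\tau$-walls of $W_{2j}$ and
  $W_{2j+1}$ survive as disjoint two-sided hypersurfaces $\Sigma_{2j}$ and
  $\Sigma_{2j+1}$ of $V_j$. They contain the singular set, and make there an
  angle $\pi+O(1/N)$ on each side. They are totally geodesic if $c_j=0$.

  Formula \eqref{eq:cross} gives an isometry
  $\Sigma_{2j+1}\to\Sigma_{2j+2}$. Cut all the $V_j$ along these
  hypersurfaces, and again glue positive sides to corresponding negative
  sides. One of $c_j$ and $c_{j+1}$ vanishes, so the singular set is still a
  submanifold of codimension 2, with cone angles $2\pi+O(1/N)$.

  Finally extend $A$ to $\Z^m$ by fixing the last coordinate, and let
  $\hat A\in O(\Lambda)$ be the induced isometry. The map
  $(a,z)\mapsto(\hat AaA^{-1},\hat Az)$ lowers the index by $2N$ and
  respects the gluings. Let $M_0$ be the quotient. It is made of the pieces
  of $W_0,\dots,W_{2N-1}$.

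  \emph{Volume.} Define the height $y(a,z)$ as the maximum of
  $|\la z,w\ra|^{-1}$ over the nonzero isotropic $w\in\Lambda\cap a^\perp$.
  Two such vectors which are not proportional satisfy
  $$1\leq|\la w,w'\ra|\leq2|\la z,w\ra\la z,w'\ra|.$$
  So $\{y>2\}$ is a disjoint union of horoballs. If one of our walls meets
  the horoball of $w$ at $z$, then
  $|\la e,w\ra|\leq|e^\parallel|\,|\la z,w\ra|<1$, so $e\perp w$. Hence the
  set $\{y>2\}$, and the function $y$ on it, are well defined on $M_0$.

  A pair $(a,z)$ defines a positive form $q$ on $\Lambda\otimes\R$, obtained
  by reversing the sign of $\la\cdot,\cdot\ra$ on $a(\R^m)\oplus\R z$.
  Suppose $0\leq s<2N$ and $y\leq4$. Then $q\geq1/(CN)$ on
  $\Lambda\setminus\{0\}$. Indeed, by integrality a shorter vector would be
  isotropic and orthogonal to $a$, and would give $y>4$. By reduction theory
  \cite{Bor69}, $q$ can be moved by $O(\Lambda)$ into a fixed finite union
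  of Siegel sets, and then
  $$ (CN)^{-1}|\cdot|^2\leq q\leq CN|\cdot|^2 $$
  for the standard Euclidean norm. It follows that $|a|,|z|\leq CN$. This
  leaves at most $N^c$ frames, and for each of them a set of points $z$ of
  volume at most $N^c$. Since $\Gamma$ has finite index in $O(\Lambda)$, the
  set $\{y\leq4\}\subset M_0$ is compact, of volume at most $N^c$. The
  volume of $\{y>2\}$ is a fixed multiple of that of $\{2<y\leq4\}$.

  In the same coordinates, an element of $\Gamma$ which fixes $a$ and moves
  $z$ by at most $2$ has entries $O(N)$. So there are at most $N^c$ such
  elements. The unit ball about $z$ meets at most one wall of each of the
  three labels, by lemma \ref{lem:walls} and $y\leq4$. These walls belong to
  a pencil, with angles bounded below. So the piece of this ball which
  contains $z$ has volume bounded below, and its image in $M_0$ has volume
  at least $N^{-c}$. In particular, each component of $\{y=3\}$ has diameter
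  at most $N^c$.

  \emph{Cusps.} Take a component of $\{y>2\}$, and a base point $(a,z)$ in
  it, lying in $V_{j_0}$. Let $w$ be the corresponding primitive isotropic
  vector. Along a path in this component, $w$ is fixed and the frame changes
  by \eqref{eq:cross}, always with $e\perp w$.

  Let $E$ be the group generated by the wall vectors of $a$ which are
  orthogonal to $w$, and have a label $\tau$, $\ell_j$ or $\ell_j+\tau$ with
  $|j-j_0|\leq2d(d+1)$. Their walls have a common point at infinity, so $E$
  is totally isotropic by lemma \ref{lem:walls}. By the same lemma and
  induction, as long as the path stays in this range of $j$, all the wall
  vectors which it crosses lie in $E$, and the elements of $E$ keep their
  labels. An element of $E$ of label $0$ is a multiple of $w$.

  Choose $e_1,\dots,e_k\in E$ whose labels form a basis of the group of
  labels of $E$. Choose an orthonormal basis $(p_i)$ of a complement of $w$
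  in $a^\perp\cap E^\perp\cap w^\perp$. The functions
  $$ Z_i=\frac{\la z,e_i\ra}{3\la z,w\ra},\qquad
     Z'_i=\frac{\la z,p_i\ra}{\la z,w\ra} $$
  are continuous across the walls, and are preserved by the above
  transvections. In a piece of index $s$, formula \eqref{eq:proj} shows that
  the metric is
  \begin{equation}\label{eq:cusp}
    y^{-2}\big(dy^2+18\bar F_s(dZ)+|dZ'|^2\big).
  \end{equation}
  Here $\bar F_s$ is the form induced by $F_s$ on the quotient of $\R^m$ by
  the common kernel of the labels. There are two cases.

  Suppose first that the labels of $E$ do not generate $(\Z^m)^*$. To go
  through $V_j$ from $\Sigma_{2j}$ to $\Sigma_{2j+1}$, or conversely, a path
  must meet a $\tau$-wall and a wall of label $\ell_j$ or $\ell_j+\tau$.
  Over a whole cycle of values of $j$, these labels generate $(\Z^m)^*$. So
  no path leaves our range of $j$, and $\bar F_s$ is constant up to a factor
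  $1+O(1/N)$. By completeness, $(Z,Z')$ identifies the universal cover of a
  level of $y$ with $\R^m$. A deck transformation comes from an element of
  $\Gamma$ which fixes $w$, and fixes $E$ modulo $w$. So it translates $Z$
  and acts isometrically on $Z'$. Its linear part preserves a lattice, has
  finite order and is trivial modulo $3$, hence is trivial. Thus
  \eqref{eq:cusp} is within $O(1/N)$ of a hyperbolic cusp over a torus.

  Suppose now that the labels generate $(\Z^m)^*$. Take for their basis the
  coordinates, so that $Z=(x,\tau)$ and there is no $Z'$. The totally
  isotropic group $3\Z w\oplus\bigoplus\Z e_i$ consists of wall vectors, and
  has elements of every label. By lemma \ref{lem:walls} and induction, it
  contains every wall vector met along any path. So $(Z,y)$ are again global
  coordinates, and the $\alpha$-walls are the hyperplanes $\alpha(Z)\in\Z$.

  Between two consecutive $\tau$-walls, a generic line $x=\mathrm{const}$
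  crosses one $(\ell_j+\tau)$-wall and no $\ell_j$-wall. Along it the
  exchanges $2j\leftrightarrow2j+1$ and $2j+1\leftrightarrow2j+2$ therefore
  alternate. So the index is monotone, and $s=2Nt+O(1)$ with
  $t=\pm\tau/N+\mathrm{const}$. By \eqref{eq:F}, the metric \eqref{eq:cusp}
  is within $O(1/N)$ of
  \begin{equation}\label{eq:cusp2}
    y^{-2}(dy^2+18\epsilon N^3\gamma^N).
  \end{equation}

  Let us check that the section is exactly $Y$. A deck transformation is an
  integral affine map of $Z$ whose linear part is a power $A^i$, and it
  lowers the index by $2Ni$. So it belongs to the group which defines $Y$.
  Conversely, an element of that group carries the data $(a,e_1,\dots,e_m,w)$
  of a piece to data with the same Gram matrix. The lattice spanned by
  $a(\Z^m)$ and the $e_i$ is unimodular, and its orthogonal complement is a
  hyperbolic plane containing $w$. So the two sets of data differ by a
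  unique isometry of $\Lambda$. The congruences imposed on frames and wall
  vectors show that this isometry is $\hat A^i$ modulo $3$. Hence it is a
  deck transformation.

  This second case does occur. Take $a(x)=(x,-\Phi x,0,0)$, where
  $\Phi\equiv0$ modulo $3$ and $(\Phi x)(x)=F_0(x)$. Take $w=(0,0,0,1)$ and
  the wall vectors $(0,\alpha,0,0)$. We keep only the component of $M_0$
  which contains this cusp.

  \emph{Smoothing.} Suppose that two distinct walls with the same label
  $\tau$, $\ell_j$ or $\ell_j+\tau$ pass at distance at most $\rho\leq1$
  from $z$. Then $|\la z,e-e'\ra|\leq C\rho/\sqrt N$, so
  $y\geq\sqrt N/(C\rho)$. Now a geodesic which leaves the singular set
  normally cannot return to it without meeting a second wall with one of
  these labels. Hence, in $\{y\leq20\sqrt N\}$, the singular set has an
  embedded tubular neighbourhood of radius independent of $N$. There the
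  metric is
  $$ d\rho^2+\cosh^2\!\rho\,g_{\mathrm{sing}}
     +(1+O(1/N))\sinh^2\!\rho\,d\theta^2,\qquad \theta\in\R/2\pi\Z . $$
  As in \cite{GT87}, we cut off the constant $O(1/N)$ near $\rho=0$. This
  gives a smooth metric $g_1$. On balls of a fixed radius in the universal
  cover, it is within $O(1/N)$ of a hyperbolic metric in every $C^k$ norm.

  Consider such a ball in the collar $\sqrt N\leq y\leq10\sqrt N$, and
  freeze $\bar F_s$ in \eqref{eq:cusp}. Then $(Z,Z',y)$ is a
  $(1+O(1/N))$-bilipschitz map to a hyperbolic upper half space. So it is
  uniformly within $O(1/N)$ of an isometry, as one sees by comparing
  distances to $n+1$ fixed points.

  Average the coordinates against a smooth radial kernel of $g_1$, of mass
  one and of fixed small radius. In hyperbolic space this operation
  preserves the horizontal coordinates, and multiplies $y$ by a constant,
  which we divide out. The new coordinates are equivariant, and are locally
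  within $O(1/N)$ of an isometry in every $C^k$ norm. Being uniformly close
  to the old ones, they define a diffeomorphism on a smaller collar. Through
  it, $g_1$ is within $O(1/N)$, in every $C^k$ norm, of a hyperbolic cusp or
  of \eqref{eq:cusp2}.

  In the second case put $e^r=\mathrm{const}\cdot N^{-3/2}y$. On the collar
  $e^r$ is of order $1/N$, so \eqref{eq:cusp2} differs from the metric of
  $X_N$ by $O(N^{-2})$. In both cases we interpolate on the collar with a
  cutoff function, and use the hyperbolic cusp or $X_N$ beyond it. This
  defines $(M,g)$, and (1) and (2) hold. In each end the level $r=0$ can be
  placed at a height at most $N^c$, by the above bound on the diameters. So
  (3) follows from the estimates on $M_0$.
\end{proof}

\section{Solution of the Einstein equation}\label{sec:solve}

We now deform the metric of proposition \ref{prop:approx} and prove theorem
\ref{th:main}. We use the gauge of \cite{Biq00}. As in \cite{And06,Bam12},
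the shapes of the cusps must be allowed to move.

H\"older norms are computed on local universal covers. Fix a small
$\sigma>0$. The space $C^{k,\alpha}_\sigma$ is defined by the weight equal
to $e^{\sigma r}$ on the parts $\{r\geq0\}$ of the ends, and to $1$
elsewhere. On the $i$-th end, let $\chi_i(r)$ be a cutoff function equal to
$0$ for $r\leq0$ and to $1$ for $r\geq1$. Put $\cF=C^{0,\alpha}_\sigma$, and
$$ \cE=\Big\{k=\sum\chi_iu_i+h:\ u_i\in\fd,\ h\in C^{2,\alpha}_\sigma\Big\},
   \qquad \|k\|_\cE=\max|u_i|+\|h\|_{C^{2,\alpha}_\sigma}. $$
Here $\fd$ is the space attached to the end in question. For small
$k\in\cE$, put
$$ g_k=g\,e^{\sum\chi_iu_i}+h,\qquad
   \Psi(k)=\Ric(g_k)+mg_k+\delta_{g_k}^*\cB_gk . $$
If $h=0$, then $\Psi(k)$ vanishes for $r\geq1$ by proposition
\ref{prop:model}(2). So $\Psi$ maps a ball of $\cE$ of fixed radius to
$\cF$, with second derivative bounded independently of $N$. We have
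$d_0\Psi=\frac12P$ and $\|\Psi(0)\|_\cF=O(1/N)$. What remains to be proved
is:

\begin{lemm}\label{lem:inverse}
  For a suitable norm on $\R^d$ and for large $N$, the operator
  $P:\cE\to\cF$ is invertible, and $\|P^{-1}\|\leq CN^{1/4}$.
\end{lemm}

Indeed, $\|P^{-1}\|^2\|\Psi(0)\|$ then tends to $0$. The contraction
principle gives a solution of $\Psi(k)=0$ with $\|k\|_\cE=O(N^{-3/4})$,
which is smooth by ellipticity. By the Bianchi identity, $\omega=\cB_gk$
satisfies $(\nabla^*\nabla-\Ric)\omega=0$ for the metric $g_k$. Since
$\Ric(g_k)<0$ and $\omega$ tends to $0$ at infinity, $\omega=0$. So $g_k$ is
Einstein. On the $i$-th end it is asymptotic to $ge^{u_i}$, hence to a cusp
of $S_A$ or of hyperbolic space. This is theorem \ref{th:main}.

The proof of lemma \ref{lem:inverse} uses two estimates, one on the almost
hyperbolic region and one on the ends. All the metrics which occur have
uniform bounds on the curvature and its derivatives. So, for
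$2\leq p<\infty$,
\begin{equation}\label{eq:ell}
  \|h\|_{W^{2,p}}\leq C(\|Ph\|_p+\|h\|_p).
\end{equation}
Moreover, $|h|$ is bounded at each point by a constant times the sum of its
$L^p$ mean and of $\sup|Ph|$ over the unit ball. Neither fact requires a
bound on the injectivity radius.

\begin{lemm}\label{lem:Lp}
  Let $2\leq p<\infty$. There are constants $\eta,R,C>0$ with the following
  property. Suppose that the sectional curvature is within $\eta$ of $-1$ on
  the $R$-neighbourhood of a set $\Omega$. If $h\in W^{2,p}$ has support in
  $\Omega$, then $\|h\|_p\leq C\|Ph\|_p$. If moreover $Ph\in L^2$, then
  $h\in L^2$.
\end{lemm}

\begin{proof}
  In curvature $-1$, the operator $P$ is $\Delta+2m$ on pure trace tensors.
  On trace free tensors with compact support, one has Koiso's formula
  \cite{Koi78}
  \begin{equation}\label{eq:koiso}
    \la Ph,h\ra=\|d^\nabla h\|^2+\|\delta h\|^2+(m-1)\|h\|^2 .
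  \end{equation}
  On hyperbolic space, the first two terms add up to at least
  $\frac14(m-2)^2\|h\|^2$. This is the inequality of Donnelly and Xavier
  \cite{DX84} for 1-forms, whose proof by a Busemann function applies to
  forms with values in a Riemannian bundle. So $P\geq m^2/4$ on hyperbolic
  space.

  We deduce that, on hyperbolic space,
  \begin{equation}\label{eq:heat}
    \|e^{-TP}\|_{L^\infty\to L^\infty}\leq C\sqrt T\qquad(T\geq2).
  \end{equation}
  Take $|h|\leq1$, supported in the annulus of radii $j$ and $j+1$ about a
  point $z$. Then $\|h\|_2\leq Ce^{mj/2}$. The Davies--Gaffney inequality
  and the local parabolic estimate bound $|e^{-TP}h|(z)$ by
  $$ C\sup_{T-1\leq t\leq T}
     \exp\Big(\frac{mj}2-\frac{m^2t}4-\frac{(j-1)^2}{4t}\Big)
     \leq C\sup_{T-1\leq t\leq T}\exp\Big(-\frac{(j-1-mt)^2}{4t}\Big). $$
  Summing over $j$ gives \eqref{eq:heat}.

  Now let $e^{-tP}$ be the Dirichlet heat semigroup of the $R$-neighbourhood
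  of $\Omega$. By Kato's inequality its norm on every $L^p$ is at most
  $e^{Ct}$. Put $\Theta=1_\Omega e^{-TP}$. For small $\eta$, formula
  \eqref{eq:koiso} holds up to a small error, so $\Theta$ has norm at most
  $e^{-T}$ on $L^2$.

  For fixed $T\geq3$, small $\eta$ and large $R$, the norm of $\Theta$ on
  $L^\infty$ is at most $C\sqrt T$, with $C$ independent of $T$. To see
  this, lift the solutions by the exponential map at points of $\Omega$.
  When $\eta\to0$ and $R\to\infty$, they subconverge for $1\leq t\leq T$ to
  bounded solutions on hyperbolic space, to which \eqref{eq:heat} applies.

  By interpolation, the norm of $\Theta$ on $L^p$ is at most
  $e^{-2T/p}(C\sqrt T)^{1-2/p}$. This is less than $\frac12$ for a suitable
  $T$. Both assertions now follow from
  $$ (1-\Theta)h=1_\Omega\int_0^Te^{-tP}Ph\,dt, $$
  since the Neumann series converges in $L^2$ and in $L^p$.
\end{proof}

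On a model, write $h=\bar h+h^\perp$, where the invariant tensor $\bar h$ is
the average of $h$ over the small orbits. In the Nil case, we average the
components in a left invariant frame on the finite cover where $K$ is
trivial. Left invariant vector fields are divergence free, so averaging
commutes with $P$. On a small orbit of diameter $\rho\leq1$, the Poincar\'e
inequality gives, for $2\leq p\leq\infty$,
\begin{equation}\label{eq:poincare}
  \|h^\perp\|_p\leq C\rho\,(\|\nabla h^\perp\|_p+\|h^\perp\|_p).
\end{equation}

\begin{lemm}\label{lem:end}
  Suppose that the small orbits of an end have diameter at most $1$ at
  $r=0$. If $Pk=f\in C^{0,\alpha}_\sigma$ and $|k|\leq K_0e^{Hr/2}$ for
  $r\geq-1$, then on $\{r\geq0\}$ one has $k=u+h$, with $u\in\fd$ and
  $$ |u|+\|h\|_{C^{2,\alpha}_\sigma}\leq
     C(K_0+\|f\|_{C^{0,\alpha}_\sigma}). $$
\end{lemm}

\begin{proof}
  By the Schauder estimates, a bound $O(e^{\lambda r})$ with
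  $\lambda\geq-\sigma$ on $\bar k$ or $k^\perp$ implies the same bound in
  $C^{2,\alpha}$. The small orbits shrink exponentially, so
  \eqref{eq:poincare} lowers the exponent of $k^\perp$ by a fixed amount.
  After finitely many steps it reaches $-\sigma$.

  For the invariant part, write $P_\infty\bar k=\bar f+(P_\infty-P)\bar k$.
  This is an ordinary differential equation, or in the Sol case an elliptic
  equation on $[0,\infty)\times S^1$. The indicial roots solve
  $\lambda^2-H\lambda=l$, for the eigenvalues $l$ of $L$. By proposition
  \ref{prop:model}(3) they are real, and for small $\sigma$ the only one in
  $[-\sigma,H)$ is $0$. It is simple, and the corresponding solutions are
  the elements of $\fd$.

  The coefficients of $P_\infty-P$ decay exponentially. So the usual change
  of weight on a cylinder \cite{LM85} again lowers the exponent by a fixed
  amount at each step. When it crosses $0$ we split off an element
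  $u\in\fd$, and we continue with $\bar k-u$, since $Pu=0$.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:inverse}]
  Let $c\geq1$ be the exponent in proposition \ref{prop:approx}, and take
  $p=8c$. Recall that $c$ depends only on $n$. We first establish
  \begin{equation}\label{eq:main}
    \|h\|_p\leq C\|Ph\|_p\qquad(h\in W^{2,p}),
  \end{equation}
  successively for invariant tensors on $X$, for all tensors on $X$, and on
  $M$.

  Let $h$ be invariant on $X$. If it is supported near $r=-\infty$, then
  \eqref{eq:main} is lemma \ref{lem:Lp}. If it is supported near
  $r=+\infty$, then \eqref{eq:main} holds because $H/p$ is not the real part
  of an indicial root. Hence in general it holds up to a term which involves
  $h$ only on a compact set. An invariant solution of $Ph=0$ in $L^p$ is in
  $L^2$: near $-\infty$ by lemma \ref{lem:Lp} applied to a cutoff of $h$,
  and near $+\infty$ by lemma \ref{lem:end}. So it vanishes by proposition
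  \ref{prop:model}(4), and Rellich's theorem removes the extra term. The
  constant does not depend on the diameter $\delta_0$ of remark
  \ref{rem:small}.

  Next let $\chi(r)$ be equal to $1$ for $r\leq-2R_1$ and to $0$ for
  $r\geq-R_1$, with derivatives $O(1/R_1)$. Apply lemma \ref{lem:Lp} to
  $\chi h^\perp$, and \eqref{eq:poincare} to $(1-\chi)h^\perp$. This gives
  $$ \|h^\perp\|_p\leq C\|Ph^\perp\|_p
     +\big(C/R_1+C(R_1)\delta_0\big)\|h^\perp\|_{W^{1,p}} . $$
  Take $R_1$ large and then $\delta_0$ small. By \eqref{eq:ell} the last
  term is absorbed, and \eqref{eq:main} holds on $X$. Using remark
  \ref{rem:small}, we fix the norm on $\R^d$ so that this applies to all the
  $X_N$.

  On $M$, use the same kind of cutoff in each end modelled on $X_N$, and
  extend it by $1$. For large $N$, lemma \ref{lem:Lp} applies to $\chi h$,
  whose support includes the hyperbolic cusps. The estimate on $X_N$ applies
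  to $(1-\chi)h$. The commutators are absorbed as before, so \eqref{eq:main}
  holds on $M$ with $C$ independent of $N$.

  We now solve $Pk=f$. Far out in the ends, $P$ has a positive lower bound
  in $L^2$. This follows from $P_\infty\geq H^2/4$ for the invariant part,
  and from \eqref{eq:poincare} for the other part. So $0$ is not in the
  essential spectrum of the self-adjoint operator $P$. If $k\in L^2$ and
  $Pk\in\cF$, then $k=O(e^{Hr/2})$ on each end, so $k\in\cE$ by lemma
  \ref{lem:end}. Since the volume is finite, $\cE\subset W^{2,p}$ and
  $\cF\subset L^2$. Hence \eqref{eq:main} shows that the $L^2$ kernel is
  zero, and $P:\cE\to\cF$ is bijective.

  Finally, \eqref{eq:main} and the upper bound on the volume give
  $\|k\|_p\leq CN^{c/p}\|f\|_\cF$. Put $r_+=r$ on the sets $\{r\geq0\}$, and
  $r_+=0$ elsewhere. Unit balls have volume at least
  $C^{-1}N^{-c}e^{-Hr_+}$, so
  $$ |k|\leq CN^{2c/p}e^{Hr_+/p}\|f\|_\cF=CN^{1/4}e^{Hr_+/p}\|f\|_\cF . $$
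  The Schauder estimates and lemma \ref{lem:end} now give
  $\|k\|_\cE\leq CN^{1/4}\|f\|_\cF$.
\end{proof}

\begin{rem}
  The construction gives no useful control on the number of ends. The
  arguments for the Nil case in sections \ref{sec:models} and
  \ref{sec:solve} apply to any compact quotient of a nilsoliton. It is only
  in section \ref{sec:arith} that we need a torus bundle over the circle. We
  do not know whether every cusp of an Einstein solvmanifold can be closed
  up, for example those of Heber's deformations of quaternionic hyperbolic
  space.
\end{rem}

\end{document}
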